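\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\del{\partial}
\def\RR{\mathbb R}
\def\cZ{\mathcal Z}
\def\cS{\mathcal S}
\def\cC{\mathcal C}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\rr{\mathfrak r}
\def\eps{\varepsilon}
\def\ph{\varphi}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\smallskip\noindent #1.}

\begin{document}

\title{STEADY SOLITONS AT TYPE II SINGULARITIES OF THE RICCI FLOW}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every type II singularity of the Ricci flow on a closed manifold has a blow-up limit of one of three kinds: a nonflat gradient steady soliton, a singular Ricci-flat cone, or the product of a Euclidean space with an eternal flow which comes out of an asymptotically conical shrinking soliton and satisfies $|Rm|\le C/(1+|t|)$. There is no assumption on the dimension, the sign of the curvature or the blow-up rate.
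\end{abstract}
\maketitle

\section{Introduction}

Consider a solution of the Ricci flow
$$\frac{\del g(t)}{\del t}=-2Ric_{g(t)}$$
on a closed manifold which becomes singular at a time $T<\infty$. It is of type I if $(T-t)|Rm|$ is bounded, and of type II otherwise. Since Hamilton's work \cite{Ham95}, type I singularities have been expected to produce shrinking solitons, and type II singularities steady ones.

The first half of this picture is a theorem. Enders \cite{End} and Naber \cite{Nab} based Perelman's reduced distance \cite{Per} at the singular time. The resulting monotonicity formula shows that type I blow-ups are shrinking solitons \cite{Nab}, and these are nonflat at singular points \cite{EMT}. Enders only needs the `type A' bound $|Rm|\le C(T-t)^{-r}$ with $r<\frac32$. Bamler \cite{Bam2} later obtained shrinking solitons, possibly with singularities, without any curvature bound. All of these results describe the flow at the scale $\sqrt{T-t}$. At a type II singularity, even one of type A, the curvature concentrates at a much smaller scale.

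The second half is known when a differential Harnack inequality is available \cite{Ham93,Cao,Bre}, which covers dimension three (see also \cite{Ding}). It is supported by symmetric examples \cite{GZ,AIK,App,Sto}, some of which produce Ricci-flat spaces and cones, and flows near round cylinders are analyzed in \cite{BL}. To our knowledge there has been no result which produces a steady soliton from a general type II singularity. The difficulty is that the weight $e^{-f}$ in Perelman's energy grows exponentially on a steady soliton, so its monotonicity formula does not apply.

\smallskip

Our main Theorem \ref{main} states that near any sequence of points with $(T-t)|Rm|\to\infty$, some blow-up limit is
\begin{enumerate}
\item[(i)] a smooth gradient steady soliton with bounded curvature and $R>0$, or
\item[(ii)] a singular Ricci-flat cone, that is, a singular steady soliton with $R=0$, or
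\item[(iii)] a product $\RR^k\times B$, where $B$ is a \emph{bounce}.
\end{enumerate}
A bounce is an eternal flow which comes out of an asymptotically conical shrinking soliton, fails to become singular, and then has curvature $O(1/t)$. Thus bounces are the only obstruction to the second half of the picture, provided that cones count as steady solitons. In Corollary \ref{cor} we exclude them under additional hypotheses, for example $Ric\ge -C/(T-t)$.

Two questions are left open. We do not know whether bounces exist; the supercritical semilinear heat equation has analogous solutions \cite{FY}. We also do not show that (ii) is accompanied by a smooth Ricci-flat limit.

\smallskip

In section \ref{sec3} we maximize the entropy and find an eternal limit whose high curvature set is a $k$-dimensional `front'. In section \ref{sec4} we show that, far ahead of the front, the flow has $k$ space-time symmetries up to an error smaller than any power of the scale. The argument adapts Yomdin's reparametrization idea \cite{Yom}, and needs neither uniqueness nor a classification of tangent flows. In section \ref{sec5} we show that the limit is a bounce if these symmetries preserve time, and that a steady soliton appears otherwise. The last step studies the flux of an exponentially weighted energy in a moving frame, an idea familiar from travelling waves \cite{GR}. We rely throughout on the compactness theory of Bamler \cite{Bam1,Bam2}, in the form given by Fang and Li \cite{FL}.

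\section{Background on Ricci flow}

\subsection{The equation and its blow-up limits}
Let $(M^n,g(t))$, $t\in[0,T)$, be a Ricci flow on a closed manifold. We write $\square=\del_t-\Delta$, $\Delta_L$ for the Lichnerowicz Laplacian, and $\cL_X$ for the Lie derivative. For a space-time point $z$ and $\tau=t(z)-t>0$, let
$$d\nu_{z;t}=(4\pi\tau)^{-\frac n2}e^{-f_z}dvol_{g(t)},\qquad \cN_z(\tau)=\int f_z\,d\nu_{z;t}-\frac n2$$
be the conjugate heat kernel and the Nash entropy. By \cite[9.5]{Per}, $f_z$ is bounded above by the reduced distance based at $z$. That is, for any space-time curve $\gamma$ from $x$ to $z$,
\begin{equation}\label{red}
f_z(x)\le\frac1{2\sqrt{t(z)-t(x)}}\int_{t(x)}^{t(z)}\sqrt{t(z)-t}\,\big(|\dot\gamma|^2+R\big)\,dt.
\end{equation}
The \textbf{curvature radius} $\rho(x,t)$ is the supremum of all $r$ such that $|Rm|\le r^{-2}$ on the parabolic ball $B_{g(t)}(x,r)\times([t-r^2,t+r^2]\cap[0,T))$. The \textbf{space-time distance} of \cite{FL} is, for $t(z)\ge t(w)$,
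$$d(z,w)=\inf_{s\le t(w)}\max\big\{\sqrt{t(z)-s},\ W_1(\nu_{z;s},\nu_{w;s})\big\},$$
where $W_1$ is the Wasserstein distance of $g(s)$. We write $B(z,r)$ for $d$-balls.

\begin{definition}\label{defZ}
A \textbf{type II sequence} is a sequence of points $z_i$ with $(T-t(z_i))|Rm|(z_i)\to\infty$. Given one, $\cZ$ is the class of all subsequential pointed Gromov--Hausdorff limits of the parabolic rescalings $(M\times[0,T),r_i^{-1}d,z_i')$, where
$$r_i+d(z_i,z_i')=o\big(\sqrt{T-t(z_i)}\big).$$
\end{definition}

The time intervals of these rescalings exhaust $\RR$. Their entropy is uniformly bounded below, and their lower scalar curvature bounds tend to $0$. The following facts are due to Bamler \cite{Bam1,Bam2} and Fang--Li; see \cite[Theorems 1.3, 1.5, 1.9 and sections 3, 5, 7]{FL}. Here and below $c,C$ denote positive constants which may depend on the original flow.

\begin{proposition}\label{facts}
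\begin{enumerate}
\item[(a)] Every sequence as in Definition \ref{defZ} subconverges. A limit $Z$ is a proper metric space with a time function satisfying $|t(z)-t(w)|\le d(z,w)^2$. By a diagonal argument, $\cZ$ is compact and invariant under rescaling and change of base point.
\item[(b)] $\rho$ is $C$-Lipschitz and passes to limits. The regular set $\{\rho>0\}$ is a smooth Ricci flow space-time with $R\ge0$, on which the convergence is smooth. In a time slice, $d$ is at most the Riemannian distance and $B(z,r)$ has volume at most $Cr^n$. For $r\le\rho(z)/2$, the parabolic ball of radius $r$ lies between $B(z,cr)$ and $B(z,Cr)$. Using backward parabolic balls in the definition changes $\rho$ by a bounded factor.
\item[(c)] For every $z\in Z$, $\nu_{z;t}$ is a probability measure on the regular set, and it gives mass at least $\frac34$ to $B(z,C\sqrt{t(z)-t})$. Its density converges smoothly when spaces and points converge.
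\item[(d)] $\cN_z(\tau)$ is nonincreasing in $\tau$ and passes to limits, and $\cN_z(\infty)$ does not depend on $z\in Z$.
\item[(e)] If $\cN_z$ is constant, then the regular part of $\{t<t(z)\}$ is self-similar, has connected time slices, and satisfies $Ric+\nabla^2f_z=\frac1{2\tau}g$.
\end{enumerate}
\end{proposition}

Points with $\rho=0$ are called \textbf{singular}, and they form the set $\Sigma$. Suppose that in (e) the point $z$ is singular and $Ric=0$ for $t<t(z)$. Then the soliton is a static Ricci-flat metric cone other than $\RR^n$ \cite[Theorem 2.18]{Bam2}, and we call $Z$ a \textbf{singular Ricci-flat cone}.

\subsection{Gradient solitons}
A gradient soliton $Ric+\nabla^2f=bg$ is \textbf{shrinking} if $b>0$ and \textbf{steady} if $b=0$. It satisfies the local identities
\begin{equation}\label{solid}
\nabla R=2Ric(\nabla f),\qquad \Delta R+2|Ric|^2=2bR+\langle\nabla R,\nabla f\rangle.
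\end{equation}

\begin{lemma}\label{two}
A metric which is a gradient soliton for two different constants $b_1,b_2$ is Ricci-flat.
\end{lemma}
\begin{proof}
We have $\langle\nabla R,\nabla f_1\rangle=2Ric(\nabla f_1,\nabla f_2)=\langle\nabla R,\nabla f_2\rangle$. So \eqref{solid} gives $b_1R=b_2R$, and then $Ric=0$.
\end{proof}

Consider a complete shrinking soliton with $b=\frac12$ and bounded curvature. Its potential grows quadratically and has a minimum point $x_0$. Let $\|\cdot\|$ be the norm of $L^2(e^{-f})$, and set $\Delta_f=\Delta-\nabla_{\nabla f}$, $\dv_f=e^f\dv e^{-f}$ and $L=\Delta_f+2Rm$. We use the following standard facts (see \cite{CM}). One has $\int f|X|^2e^{-f}\le C(\|X\|^2+\|\nabla X\|^2)$, the operators $\Delta_f$ and $L$ have discrete spectrum, and
\begin{equation}\label{comm}
L\,Ric=Ric,\qquad \dv_f L=(\Delta_f+\tfrac12)\dv_f.
\end{equation}
On the associated flow, the equation $\del_tH=\Delta_LH$ becomes $\del_sH=LH$ in self-similar coordinates, with $s=-\log|t|$. If $\Lambda$ bounds the operator $2Rm$, then $|e^{sL}H|\le e^{\Lambda s}e^{s\Delta_f}|H|$. Wang's Harnack inequality \cite{Wang} states that
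$$(e^{s\Delta_f}u)^2(x)\le (e^{s\Delta_f}u^2)(x')\exp\frac{\operatorname{dist}^2(x,x')}{2(e^s-1)}.$$
Integrating over $x'$ near $x_0$, we get for $s\ge1$
\begin{equation}\label{hyper}
|e^{sL}H|(x)\le Ce^{\Lambda s}\exp\big(Ce^{-s}\operatorname{dist}^2(x,x_0)\big)\,\|H\|.
\end{equation}

\subsection{Heat functions}
On a closed Ricci flow, the equation $\square\ph=0$ preserves the bound $|\nabla\ph|\le1$. A \textbf{heat function} on $Z\in\cZ$ is a limit of such solutions on the approximating flows. It is \textbf{ancient} if their initial times tend to $-\infty$. An ancient heat function is $1$-Lipschitz for $d$, by the definition of $d$. Interior estimates give $|\nabla^{j+1}\ph|\le C_j\rho^{-j}$.

The next lemma is a forward version of Perelman's computation for the weighted scalar curvature; compare \cite{Str}.

\begin{lemma}\label{Glem}
Let $\ph$ be an ancient heat function and $p\in\RR$. Set
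$$h=\nabla^2\ph-p\,Ric,\qquad G=1-|\nabla\ph|^2-2p\Delta\ph+p^2R.$$
Then on the regular set
\begin{equation}\label{Gid}
\del_th=\Delta_Lh,\qquad\square G=2|h|^2,\qquad\nabla G=-2\big(h(\nabla\ph)+p\dv h\big).
\end{equation}
Moreover $G\ge0$, and $G(z)\ge\int G\,d\nu_{z;s}$ for $s<t(z)$.
\end{lemma}
\begin{proof}
Both $Ric$ and $\nabla^2\ph$ solve the Lichnerowicz heat equation. The other two identities follow from $\square|\nabla\ph|^2=-2|\nabla^2\ph|^2$, $\square\Delta\ph=2\langle Ric,\nabla^2\ph\rangle$, $\square R=2|Ric|^2$ and the Bianchi identity.

On the approximating flows we therefore have $G(z)\ge\int G\,d\nu_{z;s}$. Also $\int\Delta\ph\,d\nu_{z;s}=\int\langle\nabla\ph,\nabla f_z\rangle d\nu_{z;s}$, and $\int(|\nabla f_z|^2+R)\,d\nu_{z;s}\le\frac n{2\tau}$ by \cite{Bam1}. Taking $\tau$ large shows that $G\ge-o(1)$, uniformly on bounded time intervals. Both inequalities now pass to the limit by Fatou's lemma.
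\end{proof}

\section{Blow-up limits at a type II singularity}\label{sec3}

\subsection{Motivation}
The tip of the Bryant soliton moves at constant speed into a shrinking cylinder. In the parabolic blow-down its speed becomes infinite, and its path converges to the singular line of the cylinder. We will find, near any type II singularity, an eternal flow with the same large scale picture. Its points of high curvature blow down to the singular set $\RR^k$ of a shrinking soliton $\RR^k\times S$. The work then lies in showing that these points cannot speed up, slow down or pulsate forever.

\subsection{Main Theorem}

\begin{definition}
A \textbf{bounce} is a complete Ricci flow $(B,g(t))$, $t\in\RR$, with $|Rm|\le C/(1+|t|)$ and the following property. For $x\in B$ and any $\tau_i\to\infty$, the flows $(B,\tau_i^{-1}g(\tau_it),x)$, $t<0$, subconverge to a nonflat asymptotically conical shrinking soliton.
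\end{definition}

\begin{theorem}\label{main}
Let $(M^n,g(t))$, $t\in[0,T)$, $T<\infty$, be a Ricci flow on a closed manifold, and fix a type II sequence. Then at least one of the following holds.
\begin{enumerate}
\item[(i)] A sequence of rescalings as in Definition \ref{defZ} converges smoothly, for $t\le0$, to a complete gradient steady soliton with bounded curvature and positive scalar curvature.
\item[(ii)] Some $Z\in\cZ$ is a singular Ricci-flat cone.
\item[(iii)] Some $Z\in\cZ$ is a product $\RR^k\times B$, where $k\ge0$ and $B$ is a bounce.
\end{enumerate}
\end{theorem}

The proof occupies the rest of the paper. \emph{From now on we assume that} (ii) \emph{fails.}

\subsection{Limits of maximal entropy}
Choosing $\rho(z_i)\ll r_i\ll\sqrt{T-t(z_i)}$, we see that some $Z\in\cZ$ has a singular point. Let $\mu_*$ be the supremum of $\cN_z(0+)$ over all singular points of all $Z\in\cZ$, and let
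$$\cZ_*=\{Z\in\cZ:\ \cN_z(\tau)\ge\mu_*\text{ for all }z,\tau\}.$$
Take tangent flows along a maximizing sequence and pass to a limit. This gives a singular point with $\cN_z\equiv\mu_*$, in a space which belongs to $\cZ_*$ by Proposition \ref{facts}(d). The class $\cZ_*$ is compact and invariant under rescaling and change of base point. By monotonicity, every singular point of every $Z\in\cZ_*$ has constant entropy $\mu_*$.

\begin{lemma}\label{model}
Let $Z\in\cZ_*$ have a singular point $z$ with $t(z)=0$. Then $\Sigma\subset\{t=0\}$, and $\{t<0\}$ is the flow of a smooth complete shrinking soliton $\RR^{k(Z)}\times S$ with $R>0$, where $S$ has no parallel vector field. For each $w\in\Sigma$ there is $v(w)\in\RR^{k(Z)}$ with
$$f_w=\frac{|\cdot-v(w)|^2}{4|t|}+f_S.$$
The map $v:\Sigma\to\RR^{k(Z)}$ is bijective, and $d(w,w')\le|v(w)-v(w')|\le Cd(w,w')$ with $C$ independent of $Z$.
\end{lemma}
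\begin{proof}
Two singular points at different times would give (ii), by Proposition \ref{facts}(e) and Lemma \ref{two}. Hence the negative time slices are smooth and connected. They are complete because $Z$ is proper. They are not Ricci-flat, so $R>0$ by the strong maximum principle. A parallel field $X$ equals $2|t|\nabla(Xf_z)$, so it splits off a line. The difference $f_w-f_z$ has vanishing Hessian, and both kernels have mass one. This gives the formula for $f_w$.

The kernels are positive, so compactness of $\cZ_*$ yields
\begin{equation}\label{K}
|\nabla f_w|(x)\le C_A|t(x)|^{-\frac12}\qquad\text{if }t(x)<0,\ d(x,w)\le A\sqrt{|t(x)|}.
\end{equation}
Applied to $w$ and $w'$ at time $-d(w,w')^2$, this gives the upper bound for $|v(w)-v(w')|$.

Let $x_S$ be a minimum point of $f_S$, and put $x_v(t)=(v,x_S,t)$. By self-similarity $\rho(x_v(t))$ is comparable to $\sqrt{|t|}$. So $x_v(t)$ converges as $t\nearrow0$ to a singular point $w_v$, with $d(x_v(t),w_v)=O(\sqrt{|t|})$. By \eqref{K}, $|v-v(w_v)|=O(\sqrt{|t|})$, so $v(w_v)=v$. Conversely, $\nu_{w;t}$ concentrates within $O(\sqrt{|t|})$ of both $w$ and $x_{v(w)}(t)$, so $w=w_{v(w)}$. Finally $d(w_v,w_{v'})\le|v-v'|$ by Proposition \ref{facts}(b).
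\end{proof}

Let $k$ be the largest value of $k(Z)$. Among the pointed spaces $(Z,z)$ of Lemma \ref{model}, let $\cS$ consist of those with $k(Z)=k$, and let $\cS(A)$ consist of those with $d(\cdot,\Sigma)\le A\rho$. Each $\cS(A)$ is compact.

\begin{lemma}\label{Slem}
The function $k(Z)$ is continuous on each $\cS(A)$. The class $\cS$ is compact and contained in $\cS(C_0)$ for some $C_0\ge1$. For members of $\cS$, the factor $S$ is compact or asymptotically conical. Finally, there is $\theta\in(0,\frac12)$ such that on the slice $t=-1$ of every member of $\cS$,
\begin{equation}\label{gap}
\Delta_f+\tfrac12\le\theta\quad\text{on vector fields orthogonal to the parallel ones.}
\end{equation}
\end{lemma}
\begin{proof}
Let $Z_i\to Z$ with $k(Z_i)$ constant. The parallel fields converge to a subspace $E\subset\RR^{k(Z)}$ of dimension $k(Z_i)$. By Lemma \ref{model} and convergence of the kernels, the limits of points of $\Sigma_i$ are exactly the points of $v^{-1}(E)$. Hence $\Sigma_i\to\Sigma$ if and only if $k(Z)=k(Z_i)$. In $\cS(A)$ the first condition holds, which proves continuity. In $\cS$ the second holds by maximality, which proves compactness.

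If there were no $C_0$, we would find members of $\cS$ and points with $d(x_i,\Sigma_i)=d(x_i,z_i)=1$ and $\rho(x_i)\to0$. This contradicts $\Sigma_i\to\Sigma$. In particular $|Rm|\le C/|t|$ on members of $\cS$.

A point $(0,x,-1)$ with bounded $\rho$ is at bounded distance from some $w\in\Sigma$, and $v(w)$ is bounded by \eqref{K}. So such points lie in a compact set. Thus $|Rm|\to0$ at infinity on $S$, and a noncompact $S$ is asymptotically conical by \cite{MW}.

If \eqref{gap} failed, there would be fields $X_i$ orthogonal to the parallel ones with $\|X_i\|=1$ and $\|\nabla X_i\|\to0$. As $\int f|X_i|^2e^{-f}$ is bounded, they would subconverge strongly to a $(k+1)$-st parallel field on a member of $\cS$.
\end{proof}

\subsection{The front}

\begin{proposition}\label{front}
There is $Z\in\cZ_*$ without singular points such that the \textbf{front} $F=\{\rho\le1\}$ is nonempty and
\begin{equation}\label{DF}
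d(\cdot,F)\le4C_0\rho.
\end{equation}
Moreover, for $w_i\in F$ and $r_i\to\infty$, every limit of $(Z,r_i^{-1}d,w_i)$ lies in $\cS$, and $F$ converges to its singular set.
\end{proposition}
\begin{proof}
Let $(M_i,x_i)$ be rescalings of the original flow which converge to some $(Z_0,x)\in\cS$. Call a space-time point $y$ of $M_i$ a \emph{pit} if $\rho>\rho(y)/2$ on $B(y,2C_0\rho(y))$. By repeatedly halving $\rho$, we see that every point $z$ at bounded distance from $x_i$ has a pit within distance $4C_0\rho(z)$. Since $Z_0\in\cS(C_0)$, the supremum $\eta_i$ of $\rho$ over the pits in $B(x_i,1)$ tends to $0$.

There is a pit $y_i\to x$ such that, with $\rho_i=\rho(y_i)$, all pits $y\in B(x_i,1)$ satisfy
\begin{equation}\label{pit}
\rho(y)\le2\rho_i+\sqrt{\eta_i}\,d(y,y_i).
\end{equation}
To find it, start at a pit near $x_i$ and move to a violating pit for as long as there is one. Each move doubles $\rho$, and the total displacement is at most $2\sqrt{\eta_i}$.

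Let $Z$ be a limit at $y_i$ at scale $2\rho_i$, with base point $y$. It lies in $\cZ_*$ by monotonicity of the entropy, and \eqref{pit} gives \eqref{DF}.

Now let $w_i$ satisfy $\rho(w_i)\le3\rho_i$ and $\sqrt{\eta_i}\,d(w_i,y_i)\le\rho_i$. By \eqref{pit}, every limit at $w_i$ at scales $\rho_i\ll s_i\le1$ lies in $\cS(4C_0)$. This class is the disjoint union of the compact sets $\cS$ and $\cS(4C_0)\setminus\cS$. For $s_i=1$ the limit is in $\cS$. If the limit at some other scales were not, there would be intermediate scales $s_i'$ and $s_i'/2$ with limits in different sets. This is impossible, because those limits are rescalings of each other. By a diagonal argument, all the blow-downs of $Z$ in the statement lie in $\cS$. The convergence of $F$ follows from \eqref{DF}.

Suppose that $Z$ had a singular point. By Lemma \ref{model} its past would be a shrinking soliton, which equals its own blow-down. So $Z\in\cS\subset\cS(C_0)$. This contradicts the bound $\rho\ge\rho(y)/2$ on $B(y,2C_0\rho(y))$.
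\end{proof}

We fix this $Z$. For $w\in F$, the \textbf{core of depth $\tau$} and radius $A$ is
$$\cC(w,\tau,A)=\{z:\ t(z)=t(w)-\tau,\ d(z,w)\le A\sqrt\tau\}.$$
Statements about cores are meant for $\tau$ large depending on $A$. By Proposition \ref{front}, the rescaled flow near a core is then as close as we like to a member of $\cS$, uniformly in $w$. In particular $R$ is comparable to $1/\tau$ there. We fix $A_0$ such that $\cC(w,\tau):=\cC(w,\tau,A_0)$ has volume at least $c\tau^{n/2}$. Define
$$\omega(s)=\sup\{|t(w)-t(w')|:\ w,w'\in F,\ d(w,w')\le s\}\le s^2.$$

\begin{lemma}\label{chain}
There is $s_0$ such that for $s\ge s_0$, any $w,w'\in F$ are joined by a chain in $F$ with at most $C(1+d(w,w')/s)^{3/2}$ steps, each of length at most $s$. Hence $\omega(s')\le C(s'/s)^{3/2}\omega(s)$ for $s'\ge s\ge s_0$.
\end{lemma}
\begin{proof}
Fix $j$. If $d(w,w')$ is large, Lemma \ref{model} and Proposition \ref{front} give a chain with at most $Cj$ steps of length at most $d(w,w')/j$. Here $C$ does not depend on $j$. Choose $j$ with $Cj\le j^{3/2}$ and iterate.
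\end{proof}

\section{Almost symmetries ahead of the front}\label{sec4}

For a constant $\delta_0>0$, to be fixed in Lemma \ref{steplem}, let
$$\rr(\tau)=\sup\{r:\ \omega(r\sqrt s)\le\delta_0s\text{ for all }s\ge\tau\}\in[0,\infty].$$
This function is nondecreasing, and $\rr(\tau)\ge c\tau^{1/6}$ for large $\tau$ by Lemma \ref{chain}. The main result of this section is the following

\begin{proposition}\label{sym}
There are $p\in\RR^k$ and $\ph:Z\to\RR^k$ such that $e\cdot\ph$ is an ancient heat function for every unit vector $e$, and such that on all cores $\cC(w,\tau,A)$
\begin{equation}\label{symest}
|\nabla^2\ph_i-p_iRic|\le C_Ae^{-c\,\rr(\tau)},\qquad|\langle\nabla\ph_i,\nabla\ph_j\rangle-\delta_{ij}|\le C_A\tau^{-\frac12}.
\end{equation}
If $\tau$ is large and $\rr(\tau)=\infty$, then $\nabla^2\ph_i=p_iRic$ on the whole component of the time slice which contains $\cC(w,\tau)$.
\end{proposition}

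The idea is to move the flow along the front and control many derivatives of the resulting curve of flows. From one scale to the next, every derivative grows by at most the same factor, while shortening the curve gains much more on high derivatives than on low ones. The first derivative is controlled separately, because all flows on the curve are almost solitons.

\subsection{Families}
Fix $w\in F$, a real valued heat function $\ph$ and a scale $\tau$. Rescale so that $\tau=1$, treating $\ph$ as a length. A \textbf{family of size $a>0$} consists of a smooth function $u$ on $[-1,1]$ and an integral curve $z(\sigma)$, $\sigma\in[-1,1]$, of the space-time vector field
$$X_\sigma=a\nabla\ph+u(\sigma)\del_t,\qquad z(0)\in\cC(w,\tau).$$
When working with a given $\sigma$, we shift time so that $t(z(\sigma))=-1$, and we require $\ph$ to be defined for $t\ge-3$. We write $\delta$ for the distance, within each time slice, from the worldline of $z(\sigma)$. Set
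$$h_0=g,\qquad h_{j+1}=Dh_j,\qquad D=\del_\sigma+a\cL_{\nabla\ph}+u\,\del_t.$$
The flow $\Phi_\sigma$ of $X_\sigma$ maps time slices to time slices, and $\Phi_\sigma^*h_j=\del_\sigma^j\Phi_\sigma^*g$. We have
$$h_1=2a\nabla^2\ph-2u\,Ric,\qquad a\,\del_t\nabla\ph=\dv h_1-\tfrac12\nabla\tr h_1.$$
So $[D,\del_t]$ is the Lie derivative along a field which is linear in $\nabla h_1$. By naturality, $[D,\Delta_L]$ is the variation of $\Delta_L$ in the direction $h_1$. Applying $D$ repeatedly to $\del_th_1=\Delta_Lh_1$ therefore gives
\begin{equation}\label{hj}
(\del_t-\Delta_L)h_j=P_j.
\end{equation}
Here $P_j$ is a universal sum of contractions of products of at least two factors $h_{j_1},\dots,h_{j_l}$ with $j_1+\dots+j_l=j$. Each product carries either two covariant derivatives or one factor $Rm$. Note that $a$ and $u$ do not appear.

Given constants $m$ and $\eps$, the family is \textbf{$r$-good} if for all $\sigma$
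$$|h_j|\le\eps e^{j\delta}\qquad\text{for }1\le j\le m,\quad-2\le t\le-1,\quad\delta\le r.$$

\begin{lemma}\label{steplem}
There are constants $\gamma\in(0,\frac12)$ and $m,q,\eps,\delta_0,\tau_*,r_*$ with the following property. Suppose that there is an $r$-good family of size $a$ at scale $\tau$, where
$$\tau\ge\tau_*,\qquad r\ge r_*,\qquad\omega(2r\sqrt\tau)\le\delta_0\tau,\qquad a\le e^{r/4}.$$
Then $|h_1|\le Ce^\delta$ for $-2\le t\le-e^{-q}$ and $\delta\le r/2$. Moreover, for every $0<a'\le e^{(\frac12-\gamma)q}a$ there is an $r$-good family of size $a'$ at scale $e^{-q}\tau$, with the same $w$ and $\ph$.
\end{lemma}

\begin{proof}
Fix $\gamma\in(\theta,\frac12)$, with $\theta$ from \eqref{gap}. Fix $\Lambda\ge1$ such that the operator $2Rm$ is bounded by $\Lambda/|t|$ wherever $\rho\ge\sqrt{|t|}/(8C_0)$. Fix $m\ge3$ with $m\gamma>\Lambda$. Let $q$ be large, as determined in step 5, and put $\delta_0=e^{-q}/100$. In this proof $C$ is independent of $q$, while $C_q$ may depend on it.

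If the lemma fails for this $q$, there is a sequence of counterexamples with $\eps\to0$, in which $\tau$ and $r$ are as large as we wish in terms of $\eps$. We may assume that all cores of depth at least $\tau/2$ have neighborhoods of radius $1/\eps$ which are $\eps^2$-close in $C^{[1/\eps]}$ to solitons from $\cS$. We may also assume that the rescalings at $w$ converge to some $Z'\in\cS$. The proof has 5 steps.

\step{1} \emph{The geometry near $z(\sigma)$.} We claim that $z(\sigma)$ lies in a core of depth $1+o(1)$ and bounded radius, centered at some $w(\sigma)\in F$.

Fix a large $A'$, and suppose that up to a given $\sigma$ the curve stays in cores of radius $A'$ and depth in $[\frac12,2]$. The geometry there is bounded, so interior estimates bound all derivatives of $h_1$ by $O(\eps)$. Hence $\Phi_\sigma^*g-g\to0$ smoothly on every fixed ball about $z(0)$. In particular $R(z(\sigma))\ge c$. By \eqref{DF} there is $w(\sigma)\in F$ within a distance $C$ which does not depend on $A'$. Points of $F$ at bounded distance have the same time up to $o(1)$. The limit slice through $z(\sigma)$ is isometric to the slice $t=-1$ of $Z'$, so the depth is $1+o(1)$ by Lemma \ref{two}. The claim follows by continuity in $\sigma$.

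Now consider a point with $-3\le t\le-e^{-q}/4$ and $\delta\le r+1$. Any point of $F$ within distance $1$ of it lies within $2r$ of $w(\sigma)$, and so has time at least $-\delta_0-o(1)$. Thus $d(\cdot,F)\ge\sqrt{|t|}/2$, and
\begin{equation}\label{typeI}
\rho\ge\sqrt{|t|}/(8C_0)\qquad\text{on this region.}
\end{equation}

\step{2} \emph{A crude bound.} The tensor $h_j+2u^{(j-1)}Ric$ is a polynomial in $a,u,\dots,u^{(j-2)}$. It has weight $j$ if $a$ has weight $1$ and $u^{(i)}$ has weight $i+1$. Its coefficients are iterated derivatives of $g$ along $\nabla\ph$ and $\del_t$, which are bounded by \eqref{typeI} and $|\nabla\ph|\le1$. At $z(\sigma)$ we have $|h_j|\le\eps$ and $|Ric|\ge c$. Induction gives $|u^{(j-1)}|\le C(1+a)^j$.

Hence $h_j$ and any fixed number of its derivatives are bounded by $C_q(1+a)^j$ for $-2\le t\le-e^{-q}/2$ and $\delta\le r$. Since $a\le e^{r/4}$ and $r$ is large, this is at most $\eps e^{j\delta}$ where $\delta\ge r/2$.

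\step{3} \emph{Propagation.} We claim that for $1\le j\le m$
\begin{equation}\label{prop}
|h_j|\le C\eps|t|^{-\Lambda}e^{j\delta}\qquad\text{for }-1\le t\le-e^{-q}/2,\quad\delta\le r/2.
\end{equation}
Suppose this holds for all smaller indices. Interior estimates for \eqref{hj}, together with step 2, then bound the derivatives of $h_i$, $i<j$, by $C_q\eps e^{i\delta}$. So
$$\square|h_j|\le\Lambda|t|^{-1}|h_j|+C_q\eps^2e^{j\delta}.$$
By \eqref{typeI}, Laplacian comparison and \cite[8.3]{Per}, we have $\square\sqrt{1+\delta^2}\ge-C|t|^{-1/2}$ in the barrier sense. Therefore
$$v=|t|^{-\Lambda}\exp\big(j\sqrt{1+\delta^2}-C'\sqrt{|t|}\big)$$
satisfies $\square v\ge(\Lambda|t|^{-1}+1)v$, for some $C'$ independent of $q$. We compare $|h_j|$ with $C\eps v$, using goodness at $t=-1$ and step 2 at $\delta=r/2$. Since $C_q\eps\to0$, this proves \eqref{prop}, and with it the first assertion of the lemma.

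It follows that $\Phi_\sigma^*g-g$ and $\Phi_\sigma^*\del_t-\del_t$ are $O(\eps)$ on compact sets. For $j<m$ the tensors $\eps^{-1}\Phi_\sigma^*h_j$ subconverge, uniformly in $\sigma$, to $\del_\sigma^{j-1}H_1(\sigma)$. Here $H_1(\sigma)$ solves $\del_tH_1=\Delta_LH_1$ on $Z'$ and is $C^{m-2,1}$ in $\sigma$. It satisfies $|\del_\sigma^{j-1}H_1|\le C|t|^{-\Lambda}e^{j\delta}$ for $j\le m$.

\step{4} \emph{The fast modes of $H_1$.} We work at $t=-1$ and fix $\sigma$. Both $g$ and $\Phi_\sigma^*g$ solve $Ric+\nabla^2f-bg=O(\eps^2)$ on compact sets, with potentials $f_0,f_\sigma$ and constants $b_0,b_\sigma\to\frac12$. Both metrics also have $k$ almost Euclidean coordinates, with Hessian $O(\eps^2)$. By adding these and constants, we arrange that $f_0$ and $f_\sigma$ converge to the potential $f$ of $Z'$, that they agree at $z(0)$, and that $\nabla(f_\sigma-f_0)\perp\RR^k$ at $z(0)$. Subtracting the two equations gives
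$$\nabla^2(f_\sigma-f_0)-(b_\sigma-b_0)g=O(\eps).$$
It follows that $|\nabla(f_\sigma-f_0)|(z(0))+|b_\sigma-b_0|=O(\eps)$. Otherwise we could divide by this quantity and obtain a limit with $\nabla^2\chi=bg$. If $b\ne0$ this contradicts Lemma \ref{two}, and if $b=0$ it gives a $(k+1)$-st parallel field.

We may therefore divide by $\eps$ and pass to the limit. The linearization of $Ric+\nabla^2f-\frac12g$ is
$$-\tfrac12L\dot g+\tfrac12\cL_{\dv_f\dot g}\,g+\nabla^2\big(\dot f-\tfrac12\tr\dot g\big).$$
So $\dot g=\int_0^\sigma H_1$ satisfies $L\dot g=\cL_Xg+bg$, for a constant $b$ and a field $X$ of at most exponential growth.

Let $LE=\lambda E$ with $\lambda>\theta$. The field $\dv_fE$ is orthogonal to the parallel fields, so it vanishes by \eqref{comm} and \eqref{gap}. Since $g=2Ric+2\nabla^2f$, pairing with $E$ gives $\lambda\langle\dot g,E\rangle=2b\langle Ric,E\rangle$. Hence the component of $H_1(\sigma)$ in the eigenspaces above $\theta$ is a multiple $2\beta(\sigma)Ric$. By step 3, $\|\beta\|_{C^{m-2,1}}\le C$. The solution $H=H_1-2\beta\,Ric$ thus satisfies, in self-similar coordinates,
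\begin{equation}\label{slow}
\|H(s)\|\le Ce^{\theta s}\qquad(0\le s\le q).
\end{equation}

\step{5} \emph{The new family.} Replace $\beta$ by a smooth function which obeys the same bound and is so close in $C^{m-2}$ that \eqref{slow} persists. For $\lambda\le e^{-\gamma q}$ put
$$X'_\sigma=\lambda\big(X_{\lambda\sigma}+\eps\beta(\lambda\sigma)\del_t\big),$$
and let $z'(\sigma)$ be its integral curve through a point of $\cC(w,e^{-q}\tau)$. This curve is $o(1)$-close to $\Phi_{\lambda\sigma}(z'(0))$. We obtain a family of size $\lambda e^{q/2}a$ at scale $e^{-q}\tau$. By naturality, $D$ applied to any curvature quantity is linear in $h_1$ and its derivatives. Hence
$$h_j'(\sigma)=\lambda^j\big(h_j-2\eps\beta^{(j-1)}Ric\big)(\lambda\sigma)+O(C_q\eps^2e^{j\delta}).$$
Let $\delta'$ be the distance function of the new family, measured in the new units. In $Z'$ the worldline of $z(0)$ stays within distance $C$ of the minimum point of $f$, because $|t|(f-\mu_*)$ is nonincreasing along worldlines. So $\delta\le C+e^{-q/2}\delta'$. For $-2e^{-q}\le t\le-e^{-q}$ and $\delta'\le r$, \eqref{prop} gives
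$$|h_j'|\le C\eps\lambda^je^{\Lambda q}\exp(je^{-q/2}\delta')+o(\eps)e^{j\delta'}.$$
For large $q$ this is at most $\eps e^{j\delta'}$ if $\delta'\ge4\Lambda q$. The same holds for all $\delta'$ if $j=m$, because $m\gamma>\Lambda$.

It remains to treat $j<m$ and $\delta'\le4\Lambda q$. Apply \eqref{hyper} over the last $2\log q$ units of $s$, and use \eqref{slow}. On this region we obtain
$$\lambda|H|\le Cq^{2\Lambda}e^{(\theta-\gamma)q},\qquad\lambda^m|\del_\sigma^{m-1}H|\le Ce^{(\Lambda-m\gamma)q}.$$
Both bounds tend to $0$ as $q\to\infty$. By interpolation on $[-1,1]$, we can fix $q$ so that $\lambda^j|\del_\sigma^{j-1}H|\le\frac12$ for all $j<m$. By step 3, $|h_j'|\le(\frac12+o(1))\eps$ on this region. So the new family is $r$-good, which is a contradiction.
\end{proof}

We now give the proof of Proposition \ref{sym}.

\begin{proof}
We may assume $k\ge1$. Fix $w_0\in F$ with $t(w_0)=0$. Let $\Theta\to\infty$ along powers of $e^q$ for which the rescalings of $(Z,w_0)$ by $1/\Theta$ converge in $\cS$.

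On the slice $t=-4$ of the limit, take the projection to $\RR^k$. Compose it with the retraction onto a large ball, cut it off slowly, and multiply it by a constant slightly less than $1$. The result can be transplanted to a $1$-Lipschitz map on the approximating closed flows at time $-4\Theta$. Solving the heat equation gives maps $\ph^\Theta$ on $Z\cap\{t>-4\Theta\}$ such that each $e\cdot\ph^\Theta$ is a heat function. By uniqueness for Lipschitz solutions of the heat equation on the limit, we can arrange that their rescalings converge to the projection. After subtracting constants, $\ph^\Theta$ subconverges on $Z$ to a map $\ph$.

Fix any $w\in F$ and one component of $\ph^\Theta$, denoted by the same letter. Put
$$\tau_i=e^{-qi}\Theta,\qquad r_i=\min\{\rr(\tau_i)/3,\Theta\},\qquad a_i=\min\{e^{(\frac12-\gamma)qi}a_0,\ e^{r_i/4}\}.$$
For fixed $a_0$ and large $\Theta$, the family of size $a_0$ with $u=0$ at scale $\Theta$ is $r_0$-good. Indeed, its tensors $h_j$ tend to $0$ on compact sets, and they are bounded for $\delta\le r_0$ by the argument for \eqref{typeI}. So we may let $a_0\to\infty$ slowly with $\Theta$.

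Lemma \ref{steplem} now gives $r_i$-good families of size $a_i$ at the scales $\tau_i$, down to a fixed scale which does not depend on $w$ or $\Theta$. Evaluating $h_1$ at $\sigma=0$ and undoing the rescaling, we find numbers $\pi_i$ with
\begin{equation}\label{pi}
|\nabla^2\ph^\Theta-\pi_iRic|\le Ca_i^{-1}\tau_i^{-\frac12}e^\delta
\end{equation}
for depths in $[\tau_{i+1},2\tau_i]$ and $\delta\le r_i/2$. Comparing consecutive scales gives
$$|\pi_i-\pi_{i+1}|\le C\tau_i^{\frac12}(a_i^{-1}+a_{i+1}^{-1}).$$
The last $\pi_i$ is bounded, because $|\nabla^2\ph^\Theta|\le C/\rho$. Summing, and using $r_i\ge c\tau_i^{1/6}$, we get on cores of depth comparable to $\tau_i$
$$\tau_i^{-\frac12}|\pi_i|+\tau_i^{\frac12}|\nabla^2\ph^\Theta|\le C_A\big(\tau_i^{-\frac12}+a_0^{-1}e^{-(\frac12-\gamma)qi}\big).$$
By interior estimates, the right side also bounds the change of the Gram matrix of $\nabla\ph^\Theta$ from one scale to the next. At scale $\Theta$ this matrix tends to the identity. Summing over the scales and letting $\Theta\to\infty$ proves the second estimate in \eqref{symest}.

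In the limit, \eqref{pi} holds for $\ph$ at all large scales $\tau\in e^{q\mathbb N}$, with size $e^{\rr(\tau)/12}$ and some number $\pi(\tau)$. These numbers converge as $\tau\to\infty$, with error $O(e^{-c\,\rr(\tau)})$. Their limit does not depend on $w$, because the cores of any two points of $F$ are comparable at large depth. This gives the first estimate and the last assertion.
\end{proof}

\subsection{Flatness of the front}
By \eqref{symest}, in every blow-down $\ph$ converges to Euclidean coordinates on $\RR^k$, and on $\Sigma$ these give the map $v$. From now on we write, for $e\in\RR^k$,
$$f=t-p\cdot\ph,\qquad X_e=\nabla(e\cdot\ph)+(e\cdot p)\del_t,\qquad h_e=\nabla^2(e\cdot\ph)-(e\cdot p)Ric.$$
Then $\cL_{X_e}g=2h_e$. Let $G(e,e')$ be the bilinear form obtained by polarizing the function $G$ of Lemma \ref{Glem}. A direct computation gives $X_ef=G(e,p)+|p|^2\tr h_e$.

Fix a large $A_1$. Let $\mathcal E(\tau)$ be the supremum of $|X_ef|+\sum_{j\le4}|\nabla^jh_e|$ over unit vectors $e$ and cores of radius $A_1$ and depth at least $\tau$. On cores, $G\to0$ as the depth tends to infinity. By \eqref{Gid}, the space and time derivatives of $G$ are controlled by $h_e$ and its derivatives. Summing over dyadic depths, we conclude that
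\begin{equation}\label{Eest}
\mathcal E(\tau)\le Ce^{-c\,\rr(\tau)}.
\end{equation}
In the same way, $\mathcal E$ decays exponentially in $\tau$ if all $h_e$ do so on cores.

\begin{lemma}\label{flat}
Let $\eta>0$, let $\tau$ be large depending on $\eta$, and let $b>0$ satisfy $\mathcal E(\tau)\le b\le\tau^{-20}$. Then $|f(w)-f(w')|\le\eta\tau$ for all $w,w'\in F$ with $d(w,w')\le b^{-1/4}$.
\end{lemma}
\begin{proof}
Join $w$ to $w'$ by a chain $w_j$ with at most $Cb^{-3/8}$ steps of length at most $\sqrt\tau$. We construct points $x_j\in\cC(w_j,\tau_j,A)$, with $A$ fixed and $\tau_j=(2+o(1))\tau$ uniformly in $j$.

The scalar curvature of a soliton from $\cS$ attains its maximum. So there is $x_0$, of depth $2\tau$, with $R\ge c/\tau$ and $|\nabla R|=o(\tau^{-3/2})$. Given $x_j$, put $e=\ph(w_{j+1})-\ph(x_j)=O(\sqrt\tau)$, and obtain $x_{j+1}$ by following $X_e$ for unit time. In the blow-down this is a translation. So the path stays in cores of radius $A_1=A_1(A)$ and depth at least $\tau$, and $\ph(x_{j+1})=\ph(w_{j+1})+o(\sqrt\tau)$.

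Over all the steps together, the functions $f$, $R$, $|\nabla R|^2$ and $\Delta R+2|Ric|^2$ change by at most $C\sqrt\tau\,b^{5/8}\le C\tau^{-12}$. In particular $R(x_{j+1})\ge c/(2\tau)$. By \eqref{DF}, $x_{j+1}$ lies within $C\sqrt\tau$ of a point $w''\in F$. Then $|\ph(w'')-\ph(w_{j+1})|\le C\sqrt\tau$, and Lemma \ref{model} gives $d(x_{j+1},w_{j+1})\le A\sqrt\tau$ with $A$ depending only on $c$. Since $|\nabla R|=o(\tau^{-3/2})$ at $x_{j+1}$, identity \eqref{solid} in the blow-down shows that
$$\tau_{j+1}=(1+o(1))\frac R{\Delta R+2|Ric|^2}(x_{j+1})=(2+o(1))\tau.$$
No errors accumulate, so the induction closes. Finally $f(w_j)=f(x_j)+\tau_j+O(\sqrt\tau)$, which proves the lemma.
\end{proof}

Since $\mathcal E$ decays faster than any power, we obtain in particular
\begin{equation}\label{sub}
|f(w)-f(w')|\le C(1+d(w,w'))^{\frac12}\qquad\text{for }w,w'\in F.
\end{equation}

\section{Bounces and steady solitons}\label{sec5}

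Theorem \ref{main} follows from Propositions \ref{bounce} and \ref{steady} below.

\subsection{Symmetries which preserve time}

\begin{proposition}\label{bounce}
If $p=0$, in particular if $k=0$, then $Z=\RR^k\times B$ for a bounce $B$.
\end{proposition}
\begin{proof}
Here $f=t$. Let $\tau$ be large and suppose that $\rr(\tau)<\infty$. By \eqref{Eest} and Lemma \ref{flat}, $\omega(s_1)\le\eta\tau$ for $s_1=ce^{c\,\rr(\tau)}$. If $\eta$ is small, Lemma \ref{chain} gives
$$\omega\big(s_1\sqrt{s/\tau}\big)\le C(s/\tau)^{\frac34}\eta\tau\le\delta_0s\qquad\text{for }s\ge\tau.$$
Thus $\rr(\tau)\ge c\tau^{-1/2}e^{c\,\rr(\tau)}$. This is impossible, since $\rr(\tau)\ge c\tau^{1/6}$. So $\rr(\tau)=\infty$, and $t$ is bounded on $F$.

By \eqref{DF}, $\rho\ge c\sqrt{|t|}$ for large $|t|$. For very negative $t$, the space $Z$ is therefore a complete Ricci flow with bounded curvature. It is connected, because any two worldlines eventually lie in a common core. By Proposition \ref{sym} it splits as $\RR^k\times B$, with projection $\ph$.

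Let $t_*$ be the supremum of all $t'$ such that $\rho$ is bounded away from $0$ on $\{t\le t'\}$. By the maximum principle, $\nabla^2\ph=0$ for $t<t_*$, so the splitting persists. Translation along $\RR^k$ preserves the backward curvature radius. It therefore moves a point with $t<t_*$ and small $\rho$ to a point of $F\cap\{\ph=0\}$ with comparable $\rho$. This set is compact, because $v$ is injective in every blow-down, and $\rho>0$ on it. Hence $\rho\ge c$ on $\{t<t_*\}$. By Proposition \ref{facts}(b),(c), such a bound would extend beyond a finite $t_*$. So $t_*=\infty$.

Thus $B$ is eternal and $|Rm|\le C/(1+|t|)$. Its blow-downs are factors $S$ of members of $\cS$. If such an $S$ were compact, $B$ would be a closed eternal flow with $R>0$, which is impossible. So they are asymptotically conical by Lemma \ref{Slem}.
\end{proof}

\subsection{Symmetries which move time}

\begin{proposition}\label{steady}
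If $p\ne0$, then {\rm(i)} holds.
\end{proposition}

We rescale so that $|p|=1$, which only changes constants. Then $\square f=1$ and $|\nabla f|\le1$. Set
$$h=h_{-p}=Ric+\nabla^2f,\qquad Q=G(p,p)=R+2\Delta f-|\nabla f|^2+1.$$
By Lemma \ref{Glem},
\begin{equation}\label{Qid}
Q\ge0,\qquad\square Q=2|h|^2,\qquad\nabla Q=2\dv_fh.
\end{equation}
We look for a limit on which $Q$ vanishes.

We first introduce a height function. By Proposition \ref{facts}(b) and a partition of unity, $d$-Lipschitz functions can be smoothed on $\{\rho\ge1\}$, either at unit scale or at scale $\rho$. Let $\varrho$ be a smoothing of $\rho$ at scale $\rho$. It is comparable to $\rho$, and $|\nabla\varrho|+\varrho|\square\varrho|\le C$. For a small $\kappa>0$, let $\xi$ be a unit scale smoothing of
$$z\mapsto\inf_{w\in F}\{f(w)+\kappa\,d(z,w)\}.$$
By \eqref{sub}, $\xi-f$ is bounded on $F$. The \textbf{height} $y=\xi-f$ therefore satisfies
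\begin{equation}\label{height}
y(z)=t(w)-t(z)+O(1+d(z,w))\qquad\text{for }w\in F.
\end{equation}
On $\{\rho\ge1\}$ we have $|y|\le C\rho^2$, $|\nabla y|\le2$ and $\square y\le-\frac12$. Consequently $\square e^{-\alpha y}\ge\frac\alpha4e^{-\alpha y}$ for $0<\alpha\le\frac1{16}$. We fix $\alpha=\frac1{16}$.

For unit $e$ we have $|h_e|\le C/\rho$ and $\square|h_e|\le C_1\rho^{-2}|h_e|$ on $\{\rho\ge1\}$. Let $\Omega\subset\{\rho\ge1\}$ be closed. We call a smooth $v>0$ a \textbf{barrier} on $\Omega$ if $\square v\ge(C_1+1)\rho^{-2}v$, and if $1/v$ and $|\nabla\log v|$ are bounded on each set $\Omega\cap\{\rho\le A\}$. Sums of barriers are barriers.

\begin{lemma}\label{MP}
Let $v$ be a barrier on $\Omega$. If $|h_e|\le v$ on $\del\Omega$ and on $\Omega\cap\{\rho\ge A\}$ for some $A$, then $|h_e|\le v$ on $\Omega$.
\end{lemma}
\begin{proof}
Let $\tilde d\ge0$ be a unit scale smoothing of the distance from a point. For small $\lambda>0$, the function $\tilde v=e^{\lambda\tilde d}v$ satisfies $\square\tilde v>C_1\rho^{-2}\tilde v$ on $\Omega\cap\{\rho\le A\}$. If the claim failed, $|h_e|/\tilde v$ would have an interior maximum greater than $1$ on this set. The two differential inequalities exclude that.
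\end{proof}

We now give the proof of Proposition \ref{steady}, in 6 steps.

\begin{proof}
\step{1} \emph{Exponential decay.} For large $j$, the function $y^{-j}$ is a barrier on $\{y\ge y_0\}$ if $y_0=y_0(j)$ is large. For large $A$, the function $\varrho^2/y$ is a barrier on $\Omega=\{y\ge y_0,\ \rho^2\ge A^2y\}$, because
$$\frac{\square(\varrho^2/y)}{\varrho^2/y}\ge\frac1{4y}-\frac C{\varrho^2}-\frac C{\varrho y}.$$
By \eqref{DF} and \eqref{height}, points with $y\ge y_0$ and $\rho^2\le A^2y$ lie in cores of fixed radius and of depth comparable to $y$. There $|h_e|\le C_jy^{-j}$ by \eqref{symest}. Apply Lemma \ref{MP} on $\Omega$ to $C_jy^{-j}+\eta\varrho^2/y$ and let $\eta\to0$. This gives $|h_e|\le C_jy^{-j}$ on all of $\{y\ge y_0\}$, for every $j$.

Together with $|h_e|\le C/\rho$, this shows that $y^j|h_e|\to0$ as $\rho\to\infty$. So Lemma \ref{MP} applies on $\{y\ge y_0\}$ to $Ce^{-\alpha y}+\eta y^{-j}$. With interior estimates we get $|\nabla^jh_e|\le C_je^{-\alpha y}$.

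Follow a worldline backward from a point with $y\ge y_0$. Along it, $y$ increases at rate at least $\frac12$, and $|\del_tQ|\le Ce^{-\alpha y}$ by \eqref{Qid}. Since $\rho^2\ge cy$, the worldline eventually lies in cores of fixed radius, where $Q\to0$. We conclude that
\begin{equation}\label{exp}
Q+|\nabla^jh_e|\le C_je^{-\alpha y}\qquad\text{on }\{\rho\ge2\}.
\end{equation}
Thus $\mathcal E(\tau)\le Ce^{-c\tau}$, and Lemma \ref{flat} improves \eqref{sub}: for every $\eta>0$,
\begin{equation}\label{log}
|f(w)-f(w')|\le\eta\log(2+d(w,w'))+C_\eta\qquad\text{for }w,w'\in F.
\end{equation}

\step{2} \emph{The soliton.} Let $Q_*(\tau)$ be the infimum of $Q$ over all cores $\cC(w,\tau)$, and fix a large $\tau_1$. Suppose that $\inf_{[\tau_1,4\tau_1]}Q_*=0$. A limit along a minimizing sequence is a space in $\cZ_*$ with an ancient heat function and a regular point $z$ at which $Q=0$ and $R>0$. By the strong maximum principle, the zero set of $Q$ is a union of components of regular time slices. It is preserved along backward worldlines, and $h=0$ on it.

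We claim that $\rho$ is bounded away from $0$ on this zero set. Otherwise take a further limit, without rescaling, at zeros $z_i$ with $\rho(z_i)\to0$. Its past is a nonflat shrinking soliton by Lemma \ref{model}. By Lemma \ref{Glem}, $Q$ vanishes on the support of $\nu_{z_i;s}$. These kernels converge to a positive kernel. So $Q=0$, and hence $h=0$, on the shrinking soliton. This contradicts Lemma \ref{two}.

Therefore the component through $z$ and its past form a complete ancient flow with bounded curvature, $Ric+\nabla^2f=0$ and $R>0$. This is (i).

It remains to derive a contradiction from the assumption
\begin{equation}\label{pos}
\inf\nolimits_{[\tau_1,4\tau_1]}Q_*>0.
\end{equation}

\step{3} \emph{$Q$ controls $h$.} We first show that
\begin{equation}\label{lower}
Q\ge e^{-C\rho^2}\qquad\text{where $\rho$ is large.}
\end{equation}
Let $z\in\cC(w,\tau)$ with $\tau\ge4\tau_1$. Starting from $w$, we move in $F$ by steps of length at most $2\sqrt\tau$, each of which increases $-p\cdot\ph$ by at least $\sqrt\tau$. By \eqref{sub}, each step decreases $t$ by an amount comparable to $\sqrt\tau$. We stop at the first point $w'$ with $t(w')\le t(w)-\frac34\tau$. The number of steps is comparable to $\sqrt\tau$.

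Pass through the cores of these points while going back in time by $\tau/4$ at a constant rate. In this way $z$ is joined to every point of a core $\cC(w',\tau')$, where $\tau'\in[\frac\tau4,\frac\tau2]$, by a curve of bounded speed on which $R\le C/\tau$. The reduced distance bound \eqref{red} passes to $Z$ and gives $f_z\le C\tau$ on that core. Lemma \ref{Glem} now yields
$$Q_*(\tau)\ge e^{-C\tau}\inf\nolimits_{[\tau/4,\tau/2]}Q_*.$$
By \eqref{pos} and iteration, $Q_*(\tau)\ge e^{-C\tau}$.

For a general $z$ with large $\rho$, take a nearest $w\in F$ and put $\tau=A\rho(z)^2$, with $A$ large and fixed. By compactness, and positivity of the kernels in $\cS$, the kernel of $z$ gives mass at least $c$ to $\cC(w,\tau)$. Another application of Lemma \ref{Glem} proves \eqref{lower}.

Given $m\ge1$, use \eqref{exp} to choose $B$ such that $s:=\log(Be^{-\alpha y}/Q)\ge m$. By \eqref{lower}, $s\le\log B+C_2\rho^2$, where $C_2$ does not depend on $m$. As a function of the pair $(Q,e^{-\alpha y})$, the expression $\Psi=Qs^m$ is concave and nondecreasing in both variables. Hence
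$$\square\Psi\ge\frac{\alpha m}{4s}\Psi.$$
We fix first $m$ and then $\rho_0$ so large that $\Psi$ is a barrier on $\{\rho\ge\rho_0\}$. Since $|h|\le C\rho^{-1/2}e^{-\alpha y/2}$, Lemma \ref{MP} applies to $C\Psi+\eta e^{-\alpha y/2}$. Letting $\eta\to0$, we get
\begin{equation}\label{hQ}
|h|\le CQ\log^m(B/Q)\qquad\text{where $y$ is large.}
\end{equation}

\step{4} \emph{Choice of a time interval.} Fix $w_0\in F$ and normalize $f(w_0)=0$. Let $Y\to\infty$ be a parameter; no constant below depends on it. For a constant $C_3$ to be chosen, consider
$$\mathcal U=\{f\le-Y/2,\ d(\cdot,w_0)\le e^{C_3Y}\}.$$
By \eqref{log}, $y\ge|f|/2$ on $\mathcal U$. So on $\mathcal U$ we have $\rho^2\ge cY$, and $Q$ and $h$ are $O(e^{-\alpha|f|/2})$. Moreover
\begin{equation}\label{shi}
|\nabla^{j+1}f|\le C_jY^{-\frac j2},\qquad\Delta f=O(Y^{-1}),\qquad|\nabla f|^2=1+O(Y^{-1}).
\end{equation}
Let $x\mapsto x^s$ be the flow of $W=\del_t-\nabla f$. Then
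\begin{equation}\label{W}
\cL_Wg=-2h,\qquad Wf=Q-\tr h,\qquad WQ=\Delta_fQ+2|h|^2.
\end{equation}
By \eqref{hQ} we have $0\le\square Q\le CQ$, so $Q$ obeys the parabolic Harnack inequality at unit scale. Combining it with \eqref{hQ} and interior estimates gives, on $\mathcal U$,
\begin{equation}\label{har}
|\nabla^jh|(x)+|\nabla^jQ|(x)\le C_j\big(Y^{2m}Q(x^1)+e^{-Y^2/2}\big).
\end{equation}
Put $\eta=Y^{-4m-3}$ and $P=4m+6$, and define
$$\bar Q_\sigma(x)=\int_0^\sigma Q(x^s)\,ds,\qquad U(x)=\{t=t(x),\ f\le f(x),\ d(\cdot,x)\le Y^P\}.$$
We claim that there are $x_0$ and $\sigma\le e^{CY}$ with
\begin{equation}\label{pick}
\bar Q_\sigma(x_0)=\eta,\qquad\bar Q_\sigma\le2\eta\ \text{ on }U(x_0),\qquad-CY\le f(x_0)\le-\tfrac34Y,
\end{equation}
and such that all the flow lines involved stay in $\mathcal U$.

By \eqref{har}, $f$ and $R$ change by $O(Y^{-3})$ along a flow line as long as $\int Q\le2\eta$ and the duration is at most $e^{CY}$. Start at some $x\in\cC(w_0,Y)$. Then $R(x^s)\ge c/Y$, so $Q(x^s)\ge e^{-C_4Y}$ by \eqref{lower}. Hence $\bar Q_\sigma(x)=\eta$ for some $\sigma\le e^{C_4Y}$. We choose $C_3=C_4+1$.

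Suppose that a flow line from $U(x)$ accumulates $2\eta$ before time $\sigma$. Cut this segment into two pieces with integral $\eta$ each, and replace $(x,\sigma)$ by the initial point and the duration of the shorter piece. This at least halves $\sigma$. We always have $\sigma\ge1$, because $Q\le e^{-cY}$. So the process stops after $O(Y)$ rounds, without leaving $\mathcal U$. The lower bound for $f(x_0)$ follows from $\eta\le C\sigma e^{-\alpha|f(x_0)|/2}$. This proves \eqref{pick}.

\step{5} \emph{The change of the metric.} On $U=U(x_0)$ set
$$E=\bar Q_\sigma+\eta Y^{-nP-1}\le3\eta.$$
By the Harnack inequality, the values of $E$ at unit distance are comparable. We call a quantity \emph{negligible} if it is $O(Y^{-3}E)$ pointwise. Let $(g_s,f_s)$ be the pullback of $(g,f)$ to $U$ under $x\mapsto x^s$. By \eqref{W} and \eqref{har}, the differences $g_s-g$ and $f_s-f$ and all their derivatives are $O(Y^{2m}E)$. The same holds for the derivatives of $E$. Expressions which are quadratic in these quantities are negligible.

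Define
$$J(\dot g,\dot f)=\dv_f\dot g+\nabla(2\dot f-\tr\dot g).$$
By \eqref{Qid}, $J(-2h,Q-\tr h)=\nabla Q$. We integrate this identity and the last one in \eqref{W} over $s\in[0,\sigma]$. With $\dot g=g_\sigma-g$ and $\dot f=f_\sigma-f$, we obtain, up to negligible terms,
\begin{equation}\label{Eeq}
\nabla E=J(\dot g,\dot f),\qquad\Delta_fE=0.
\end{equation}

Fix a level $b\le f(x_0)-10$ and work on the slab $\{b-2\le f\le b\}$, away from the side boundary of $U$. Let $V=\nabla f/|\nabla f|^2$, and let $V_\sigma$ be the corresponding field of $(g_\sigma,f_\sigma)$. Solve the ordinary differential equation $[X,V]=V_\sigma-V$ along $V$, with $X=\dot fV$ on $\{f=b\}$. Then $X$ and its derivatives are $O(Y^{2m}E)$. Since $Vf=V_\sigma f_\sigma=1$, we have $V(Xf-\dot f)=(V_\sigma-V)\dot f$. So $Xf-\dot f$ and its derivatives are negligible.

Put $\tilde g=\dot g-\cL_Xg$. Linearizing the map $(g,V)\mapsto\cL_V^ig$ gives
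$$\cL_V^i\tilde g=\cL_{V_\sigma}^ig_\sigma-\cL_V^ig-\cL_X\cL_V^ig+\text{negligible terms}.$$
By \eqref{shi}, applied at both ends of the time interval, the three terms displayed on the right are $O(Y^{-i/2})$. The same is true of their first derivatives. Since $E$ is bounded below by a fixed power of $Y$, we can fix $j$ such that $Y^{-j/2}$ is negligible. Then $\cL_V^i\tilde g$ and $\nabla\cL_V^i\tilde g$ are negligible for $j\le i\le2j$.

Consider the density $\Gamma=\langle J(\tilde g,0),\nabla f\rangle\,dvol$. It is linear in $\tilde g$ and $\nabla\tilde g$. Applying $\cL_V^i$ to its coefficients, or to the connection, gives $O(Y^{-i/2})$. In each term of $\cL_V^{2j}\Gamma$, at least $j$ derivatives fall either on $\tilde g$ or on these coefficients. Hence
\begin{equation}\label{Gam}
\cL_V^{2j}\Gamma\text{ is negligible},\qquad\cL_V^i\Gamma=O(Y^{2m}E)\quad\text{for }i\le2j.
\end{equation}
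Finally, commuting derivatives shows that $J(\cL_Xg,Xf)=\dv_f(dX^\flat)+2h(X)$, where $(dX^\flat)_{il}=\nabla_iX_l-\nabla_lX_i$. So \eqref{Eeq} becomes
\begin{equation}\label{dE}
\nabla E=J(\tilde g,0)+\dv_f(dX^\flat)+\text{negligible terms}.
\end{equation}

\step{6} \emph{The flux.} By \eqref{Eeq}, the flux of $\nabla E$ through $\{f=b\}$ is nearly a multiple of $e^b$. By \eqref{Gam} and \eqref{dE}, it is also nearly a polynomial in $b$. We now conclude that it nearly vanishes.

Let $\tilde d$ be a unit scale smoothing of $d(\cdot,x_0)$. Let $\zeta$ be the function $\exp(-Y^{-2m-3}\tilde d)$, cut off between $\tilde d=Y^P/4$ and $\tilde d=Y^P/2$. Then $|\nabla^i\zeta|\le C_iY^{-2m-3}\zeta+e^{-cY}$ for $1\le i\le2j$. Define
$$\mathcal M(b)=\int_{\{f=b\}}\zeta E\,|\nabla f|,\qquad\mathcal I(b)=\int_{\{f=b\}}\zeta\,\frac{\langle\nabla E,\nabla f\rangle}{|\nabla f|}.$$
The values of $\mathcal M$ on an interval of length $2$ are comparable, up to $O(e^{-cY})$. We write $\approx$ for equality up to $O(Y^{-3}\mathcal M(b)+e^{-cY})$. The divergence theorem, \eqref{Eeq} and \eqref{shi} give
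\begin{equation}\label{ode}
\mathcal I'\approx\mathcal I,\qquad\mathcal M'\approx\mathcal I+O(Y^{-1}\mathcal M).
\end{equation}
Let $\psi\ge0$ be a fixed nonzero bump function supported in $(-2,0)$, and put $\chi=\psi^{(2j)}(f-b)$. We pair \eqref{dE} with $\zeta\chi\nabla f$ and integrate. Since $Vf=1$, \eqref{Gam} gives
$$\int\zeta\chi\,\Gamma=\int\psi(f-b)\,\cL_V^{2j}(\zeta\Gamma)\approx0.$$
Since $dX^\flat$ is antisymmetric,
$$\int\zeta\chi\,\langle\dv_f(dX^\flat),\nabla f\rangle\,dvol=-\int\chi\,dX^\flat(\nabla\zeta,\nabla f)\,dvol\approx0.$$
By the coarea formula and \eqref{ode}, it follows that
$$0\approx\int\psi^{(2j)}(s)\,\mathcal I(b+s)\,ds\approx\mathcal I(b)\int\psi^{(2j)}(s)e^s\,ds=\mathcal I(b)\int\psi(s)e^s\,ds.$$
Thus $\mathcal I\approx0$, and $|\mathcal M'|\le CY^{-1}\mathcal M+Ce^{-cY}$ for all $b\le f(x_0)-10$.

By \eqref{pick} and the Harnack inequality, $\mathcal M(f(x_0)-10)\ge c\eta$. Gronwall's lemma then shows that for any fixed large $C_5$,
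$$\mathcal M(b)\ge c(C_5)\,\eta\qquad\text{for }-C_5Y-1\le b\le-C_5Y.$$
On these levels $\bar Q_\sigma\le C\sigma e^{-\alpha C_5Y/2}\le e^{-Y}$, so $E\le2\eta Y^{-nP-1}$. Since $U$ has volume at most $CY^{nP}$, the integral of $\mathcal M$ over this interval is at most $C\eta/Y$. For large $Y$ this is a contradiction.

So \eqref{pos} is false, and step 2 gives (i). This completes the proof of Proposition \ref{steady} and of Theorem \ref{main}.
\end{proof}

\subsection{Excluding bounces}
We now drop the standing assumption that (ii) fails.

\begin{corollary}\label{cor}
Let $(M,g(t))$ be a Ricci flow on a closed manifold with singular time $T<\infty$.
\begin{enumerate}
\item[a)] Suppose that every shrinking soliton other than $\RR^n$ among its blow-up limits is the product of a Euclidean space with a closed smooth soliton. Then the flow is of type II if and only if some blow-up limit is a nonflat gradient steady soliton with bounded curvature.
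\item[b)] Suppose that $Ric\ge-\frac C{T-t}g$. If the flow is of type II, then {\rm(i)} or {\rm(ii)} holds near every type II sequence.
\end{enumerate}
\end{corollary}
\begin{proof}
a) The hypothesis excludes (ii) and (iii), so a type II flow satisfies (i). Conversely, an ancient limit of a type I flow has $|Rm|\le C/|t|$, while $\sup|Rm|$ is constant in time on a steady soliton.

b) All limits in $\cZ$ have $Ric\ge0$. On a shrinking soliton with $Ric\ge0$, the scalar curvature is nondecreasing along $\nabla f$ by \eqref{solid}. On a nonflat asymptotically conical one, it is positive and tends to $0$ along the flow lines which go to infinity. So (iii) cannot occur.
\end{proof}

\begin{remark}
Nonflat shrinking solitons of dimension at most three are quotients of spheres and cylinders. A bounce therefore has dimension at least four, and $k\le n-4$ in (iii).
\end{remark}

\end{document}
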